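\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,fullpage,hyperref}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Spc}{\mathrm{Spc}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\CAlg}{CAlg}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator*{\colim}{colim}
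\theoremstyle{plain}
\newtheorem{alphthm}{Theorem}
\renewcommand{\thealphthm}{\Alph{alphthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{setup}[prop]{Setup}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\title{Motivic homotopy types of birational symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that birational projective hyper-K\"ahler manifolds become $\A^1$-homotopy equivalent after one simplicial suspension, and that without the suspension they are equivalent only if they are isomorphic. The equivalence holds over every field of characteristic zero, for all $\Q$-factorial terminal symplectic varieties that are projective and birational over a common base. Their cohomological motives over that base are also equivalent as commutative algebras.
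\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Main result}
Wu \cite[Theorem~A]{Wu26} proved that birational projective irreducible holomorphic symplectic manifolds define equivalent commutative algebras in $\SH(\C)$. We determine how much stabilization such a comparison needs, and we remove the assumptions of smoothness, irreducibility and compactness, as well as the restriction to $\C$.

Throughout, $k$ is a field of characteristic zero, $\cH(k)$ is the unstable motivic homotopy $\infty$-category, and $\Sigma$ is the simplicial suspension.

\begin{alphthm}\label{thm:main}
Let $S$ be a separated $k$-scheme of finite type. Let $p\colon X\to S$ and $p'\colon X'\to S$ be projective morphisms from $\Q$-factorial terminal symplectic varieties that are birational over $S$.
\begin{enumerate}
\item There is an equivalence
\[
\Sigma X_+\simeq\Sigma X'_+
\]
in $\cH_\bullet(k)$. The induced equivalences of suspension spectra, in $\SH^{S^1}(k)$ and in $\SH(k)$, underlie equivalences of cocommutative coalgebras.
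\item There is an equivalence $p_*\one_X\simeq p'_*\one_{X'}$ in $\CAlg(\SH(S))$.
\end{enumerate}
The word ``terminal'' can be omitted if the birational map is an isomorphism in codimension one.
\end{alphthm}

The theorem covers birational projective primitive symplectic varieties with $\Q$-factorial terminal singularities. It also covers any two projective symplectic resolutions, or $\Q$-factorial terminalizations, of a symplectic variety. Consequences for K-theory and Chow groups are given in Corollary~\ref{cor:K}. The suspension in (1) cannot be removed.

\begin{alphthm}[Optimality]\label{thm:sharp}
Two smooth projective non-uniruled $k$-varieties that are equivalent in $\cH(k)$ are isomorphic. In particular, there are birational projective hyper-K\"ahler fourfolds that are not equivalent in $\cH(\C)$.
\end{alphthm}

For compact hyper-K\"ahler manifolds, birational models are deformation equivalent by Huybrechts \cite{Huy99} and have isomorphic Chow rings by Rie{\ss} \cite{Rie14}. Wu's theorem, which is the case of (2) with $S=\Spec\C$ and $X,X'$ smooth and irreducible symplectic, refines the latter result. In the singular setting, Bakker and Lehn \cite{BL22} proved locally trivial deformation equivalence for $\Q$-factorial terminal primitive symplectic varieties, and Namikawa \cite{Nam08} compared the terminalizations of a conical symplectic singularity by Poisson deformations. These two results concern deformation types rather than motives.

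\subsection*{The geometric input}
Rie{\ss} and Wu start from two global families with isomorphic generic fibers. We work locally instead. We factor the birational map into flops $X\to Y\leftarrow X^+$, and over each affine open subset of $Y$ we use the twistor deformations of Kaledin \cite{Kal08} and Namikawa \cite{Nam08}. These need not glue. However, they are unique up to pro-unipotent automorphisms, so they form an $\A^1$-contractible space of choices, and the resulting motivic equivalences do glue.

To pass from generic fibers to special fibers we need nearby cycles that exist after one suspension. Their construction also gives the following unstable counterpart of \cite[Theorem~B]{Wu26}.

\begin{alphthm}[Specialization over a disc]\label{thm:disc}
Let $W$ and $W'$ be smooth proper $k[[t]]$-schemes with isomorphic generic fibers. Then their special fibers satisfy $\Sigma (W_0)_+\simeq\Sigma (W'_0)_+$ in $\cH_\bullet(k)$.
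\end{alphthm}

\subsection*{Summary of the proof}
Section~\ref{sec:descent} shows that connected motivic spaces satisfy cdh descent. For loop spaces this is due to Morel and Voevodsky \cite{MV99,Voe10}. Section~\ref{sec:sp} constructs nearby cycles with coefficients in a motivic loop space. The construction is a cdh-sheafified, unstable version of Levine's punctured tubular neighborhoods \cite{Lev07}, combined with the cosimplicial scheme from Ayoub's unipotent nearby cycles \cite{Ayo07}. Sheafifying makes it invariant under modifications of the special fiber, and Section~\ref{sec:descent} allows us to compute it. Section~\ref{sec:twistor} constructs twistor deformations with parameters, and Section~\ref{sec:birational} proves Theorems~\ref{thm:main} and~\ref{thm:sharp}. The strategy of comparing special fibers through unipotent nearby cycles is taken from \cite{Wu26}.

\section{Preliminaries}

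Varieties are separated, geometrically integral and of finite type over $k$. A projective morphism is a proper morphism with a relatively ample line bundle. A \emph{symplectic variety} is a normal variety $X$ with a closed nondegenerate $2$-form $\sigma$ on $X_{\mathrm{reg}}$ that extends regularly to a resolution. It has rational Gorenstein singularities \cite[Proposition~1.3]{Bea00} and $K_X\sim0$. By normality, $\sigma$ defines a Poisson bracket on $\cO_X$.

A motivic space is an $\A^1$-invariant Nisnevich sheaf of spaces on smooth $k$-schemes. It is \emph{connected} if its Nisnevich stalks are connected. A functor on rings is \emph{finitary} if it preserves filtered colimits, and $|-|$ denotes geometric realization. We use three known facts.
\begin{itemize}
\item[(F1)] The cdh sheaves on $k$-schemes of finite type are equivalent, by restriction, to the Nisnevich sheaves on smooth schemes that send smooth blow-up squares to cartesian squares \cite[Section~4]{Voe10}. Thus the $\A^1$-invariant ones form a full subcategory $\cH_\cdh(k)\subset\cH(k)$. They extend uniquely to finitary cdh sheaves on all $k$-schemes \cite[Section~2.1]{EHIK21}, which are invariant under nil-ideals.
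\item[(F2)] A smooth blow-up square becomes cocartesian in $\cH_\bullet(k)$ after applying $\Sigma(-)_+$ \cite[Section~3, Proposition~2.29 and Remark~2.30]{MV99}.
\item[(F3)] The cdh $\infty$-topos of a finite-dimensional noetherian scheme is hypercomplete, and equivalences in it are detected by stalks at henselian valuation rings \cite[Theorem~B and Section~2.1]{EHIK21}.
\end{itemize}

Let $\cL\subset\cH(k)$ be the full subcategory of spaces equivalent to $\Omega F$ for some $F\in\cH_\bullet(k)$. Its morphisms need not be loop maps. It is closed under finite products and under $G\mapsto G^T=G(-\times T)$ for smooth $T$, and $\cL\subset\cH_\cdh(k)$ by (F2).

We can always take $F$ connected. Indeed, let $F^0\subset F$ be the component of the base point. Its motivic localization is connected \cite[Section~2, Corollary~3.22]{MV99}, so it maps back to $F^0$. Hence $F^0$ is a retract of a motivic space and is itself motivic.

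We regard a singular variety $X$ as the object of $\cH_\cdh(k)\subset\cH(k)$ corepresenting $G\mapsto G(X)$. For smooth and singular $X$ alike,
\begin{equation}\label{eq:adj}
\Map_\bullet(\Sigma X_+,F)\simeq(\Omega F)(X).
\end{equation}

\begin{defn}
Let $\cN$ be the category of separated noetherian $k[t]$-schemes of finite dimension. For $W\in\cN$, let $W_0\subset W$ be defined by $t=0$. A \emph{modification} is a proper morphism in $\cN$ that is an isomorphism over $t\ne0$. We call $W$ \emph{locally trivial} if $W$ is excellent, $W_0$ is of finite type over $k$, and each point of $W_0$ has an affine neighborhood $\Spec A\subset W$ whose $t$-adic completion satisfies $\widehat A\cong(A/t)[[t]]$ as a $k[t]$-algebra.
\end{defn}

For such an $A$, the maps
\begin{equation}\label{eq:regular}
A\longrightarrow\widehat A\longleftarrow(A/t)[t]
\end{equation}
are isomorphisms modulo $t$. They are regular by excellence, hence ind-smooth by Popescu's theorem \cite[Tag~07GC]{Stacks}.

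Let $\Delta^\bullet$ be the algebraic cosimplicial simplex. Since $\pi_0k[\Delta^\bullet]=0$, \emph{every simplicial $k[\Delta^\bullet]$-module is contractible}.

\begin{setup}\label{setup:B}
Put $\Gm=\Spec k[t^{\pm1}]$ and $B^n=\Gm^{n+1}$, with coordinates $u_0,\dots,u_n$. The coface $d^i\colon B^n\to B^{n+1}$ repeats $u_i$ if $i\le n$ and appends $1$ if $i=n+1$. The codegeneracy $s^i$ deletes $u_{i+1}$. Then $B^\bullet$ is a cosimplicial $\Gm$-scheme through $t=u_0$. As a cosimplicial $k$-scheme it has an extra codegeneracy, which deletes $u_0$. Hence $B^\bullet\to\Spec k$ is a cosimplicial homotopy equivalence.
\end{setup}

\section{Descent}\label{sec:descent}

The following proof adapts the Quillen--Gabber presentation trick.

\begin{prop}[Descent for connected spaces]\label{prop:cdh}
Every connected pointed motivic space $F$ belongs to $\cH_\cdh(k)$.
\end{prop}

\begin{proof}
For a smooth closed pair $(W,C)$, put
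\[
F^\flat(W,C)=F(\Bl_CW)\times_{F(\PP(N_{C/W}))}F(C).
\]
By (F1), we must show that $F(W)\to F^\flat(W,C)$ is an equivalence. Both sides are Nisnevich sheaves on \'etale $W$-schemes, so we may henselize $W$ at a point of $C$. Then $W=\Spec\kappa\{x_1,\dots,x_n\}$ and $C=\{x_1=\dots=x_c=0\}$, where $\kappa$ is the residue field and braces denote the henselization of the polynomial ring at the origin. The space $F(W)$ is connected, and the map is an equivalence on loop spaces by (F2). It remains to show that $F^\flat(W,C)$ is connected. We use induction on $c$, the case $c\le1$ being clear.

Let $c\ge2$ and $\alpha\in F^\flat(W,C)$. Since $F$ is connected, $\alpha$ is trivial at the generic point of $W$. So it is trivial on $W[1/g]$ for some nonzero $g\in(x_1)$. After a substitution $x_i\mapsto x_i+a_ix_1$ for $i\ge2$, with general $a_i\in k$, we have $g(x_1,0,\dots,0)\ne0$. This substitution preserves $C$.

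Put $V=\Spec\kappa\{x_2,\dots,x_n\}$. By henselian Weierstrass preparation, we may assume that $g$ is a distinguished polynomial in $\cO(V)[x_1]$. The pro-\'etale map $W\to\A^1_V$ is then an isomorphism over $\{g=0\}$, which contains $C$. By Nisnevich descent, $\alpha$ glues with the base point on $\A^1_V[1/g]$ to give $\beta\in F^\flat(\A^1_V,C)$. Here $C$ lies in $V=V\times\{0\}$ with codimension $c-1$. By induction, the image of $\beta$ under
\begin{equation}\label{eq:restr}
F^\flat(\A^1_V,C)\longrightarrow F^\flat(V,C)
\end{equation}
is trivial. We finish by showing that the fiber of \eqref{eq:restr} over the base point is contractible. By continuity, we may check this for smooth pairs $(V,C)$.

Let $P=\Bl_C\A^1_V$ and $P_0=\Bl_CV$, with exceptional divisors $E$ and $E_0$. The fiber is the space of pointed maps to $F$ from the cofiber of $E/E_0\to P/P_0$. Let $\ell\cong\A^1_C$ be the strict transform of $\A^1_C$ in $P$. Then $P\setminus\ell$ and $E\setminus\ell$ are line bundles over $P_0$ and $E_0$. So our map is equivalent to
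\[
E/(E\setminus\ell)\longrightarrow P/(P\setminus\ell).
\]
The divisor $E$ meets $\ell$ transversally in the zero section of $\A^1_C$. By homotopy purity \cite[Section~3, Theorem~2.23]{MV99}, this is the map $\mathrm{Th}(N_{\ell/P}|_C)\to\mathrm{Th}(N_{\ell/P})$, which is an equivalence by $\A^1$-invariance.
\end{proof}

\section{Specialization}\label{sec:sp}

For a $k[t]$-algebra $R$, let $R\{\Delta^n\}$ be the henselization of $R[\Delta^n]$ along $(t)$. It is finitary in $R$. Lifting arguments like the next one are used in \cite{EHKSY21}.

\begin{lem}\label{lem:lift}
Let $A$ be a $k$-algebra and $\Phi$ a finitary functor from $A$-algebras to spaces. Let $R\to R'$ be a map of $A[t]$-algebras that are ind-smooth over $A$, and suppose that it induces $R/\sqrt{tR}\cong R'/\sqrt{tR'}$. Then $|\Phi(R\{\Delta^\bullet\})|\to|\Phi(R'\{\Delta^\bullet\})|$ is an equivalence.
\end{lem}

\begin{proof}
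All the rings involved are ind-smooth over $A$. On such rings, $\Phi$ is a colimit of functors of points of smooth affine $A$-schemes $T$. Put $\bar R=R/\sqrt{tR}$. It suffices to show that $T(R\{\Delta^\bullet\})\to T(\bar R[\Delta^\bullet])$ is a trivial Kan fibration, since the same will hold for $R'$.

The map $R\{\Delta^\bullet\}\to\bar R[\Delta^\bullet]$ is surjective, and its kernel $J_\bullet$ is a $k[\Delta^\bullet]$-module, hence contractible. So this map is a trivial Kan fibration, which means that its relative matching maps are surjective. The $n$-th one has kernel inside the henselian ideal $J_n$, so it is a henselian surjection. Points of a smooth affine scheme lift along henselian surjections \cite[Tag~07M7]{Stacks}. As $T(-)$ preserves limits of rings, the claim follows.
\end{proof}

For a finitary functor $\Phi$ on $k[t]$-algebras, let $a\Phi$ be the cdh sheafification of $W\mapsto\Phi(\cO(W))$ on $\cN$. Sheafification commutes with restriction to schemes of finite type over a given $W$, and the stalk of $a\Phi$ at a henselian valuation ring $R$ is $\Phi(R)$.

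For $G\in\cL$ and a smooth affine $k$-scheme $B$ with a map to $\Gm$, put
\[
\widehat G(R)=|G(R\{\Delta^\bullet\})|,\qquad
G_B(R)=|G(R\{\Delta^\bullet\}\otimes_{k[t]}\cO(B))|.
\]
Valuation rings containing $k$ are ind-smooth over $k$ by local uniformization \cite{Zar40}. If $R$ is a valuation ring, then $R/\sqrt{tR}$ is a valuation ring or zero. So Lemma~\ref{lem:lift}, applied to $R\to R/\sqrt{tR}$, gives
\begin{equation}\label{eq:val}
\widehat G(R)\xrightarrow{\simeq}|G((R/t)[\Delta^\bullet])|\simeq G(R/t)
\qquad\text{for valuation rings }R.
\end{equation}
By (F3), it follows that $a\widehat G(W)\simeq G(W_0)$ for all $W\in\cN$. Applying this to $G^B$, and passing from $\otimes_k$ to $\otimes_{k[t]}$, we obtain a map
\[
c_B\colon G(W_0\times B)\xleftarrow{\simeq}a\widehat{G^B}(W)\longrightarrow aG_B(W).
\]
It is natural in $W$, in $G\in\cL$ and in the $\Gm$-scheme $B$. With $B^\bullet$ as in Setup~\ref{setup:B}, define
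\[
\Psi G(W)=|aG_{B^\bullet}(W)|,\qquad
\operatorname{sp}\colon G(W_0)\xrightarrow{\simeq}|G(W_0\times B^\bullet)|\xrightarrow{|c_{B^\bullet}|}\Psi G(W).
\]

\begin{prop}[Specialization for loop spaces]\label{prop:unstable}
Let $G\in\cL$. The functor $\Psi G$ sends modifications to equivalences, and $\operatorname{sp}\colon G(W_0)\to\Psi G(W)$ is an equivalence if $W$ is locally trivial.
\end{prop}

\begin{proof}
The cdh sheaf $aG_B$ is contractible on schemes where $t=0$. The first assertion therefore follows from descent for the abstract blow-up square of a modification.

For the second, we show that each $c_{B^n}$ is an equivalence. Since $B^n=\Gm\times\Gm^n$ as a $\Gm$-scheme, replacing $G$ by $G^{\Gm^n}$ reduces us to $c=c_{\Gm}$.

\emph{Step 1: a formula for $aG_{\Gm}$.} Write $G=\Omega F$ with $F$ connected. By Proposition~\ref{prop:cdh}, $F$ extends to an $\A^1$-invariant finitary cdh sheaf. Put
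\[
F_0(W)=\fib\bigl(F(W)\to F(W[1/t])\bigr),\qquad
\Lambda(W)=\fib\bigl(F_0(W)\to F(W_0)\bigr).
\]
These are finitary cdh sheaves. By $\A^1$-invariance and Nisnevich excision, both send $R\to R\{\Delta^n\}$ to an equivalence. There is a natural map
\begin{equation}\label{eq:toLambda}
G(R[1/t])\simeq\fib\bigl(F_0(R)\to F(R)\bigr)\longrightarrow\Lambda(R).
\end{equation}
Evaluating it on $R\{\Delta^\bullet\}$ and realizing gives a map $G_{\Gm}(R)\to\Lambda(R)$ over $F_0(R)$. We claim that this is an equivalence when $R$ is a henselian valuation ring.

Colimits of spaces are universal, so we may check the claim on the fiber over a point $\xi\in F_0(R)$. In simplicial degree $n$, the two fibers are the spaces of paths from the image of $\xi$ to the base point, in $F(R\{\Delta^n\})$ and in $F((R/t)[\Delta^n])$. Now $R$ is a filtered colimit of henselian local rings of smooth $k$-schemes, so $F(R)$ is connected. Choose a path in $F(R)$ from the image of $\xi$ to the base point. It identifies the map on fibers with \eqref{eq:val}, which proves the claim. By (F3), we conclude that $aG_{\Gm}\simeq\Lambda$.

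\emph{Step 2: reduction to a product.} The source and target of $c$ are Zariski sheaves on $W$ that are contractible away from $W_0$. So we may assume that $W=\Spec A$, with $A$ as in \eqref{eq:regular}. The source of $c$ sends both maps of \eqref{eq:regular} to equivalences. So does the target: apply Lemma~\ref{lem:lift} to $\Lambda$, over the base rings $A$ and $(A/t)[t]$, and recall that $\Lambda(R\{\Delta^\bullet\})$ is constant. We may therefore assume that $W=W_0\times\A^1$.

\emph{Step 3: the product.} Pullback along $W\to W_0$ gives an inverse to $a\widehat{G^{\Gm}}(W)\simeq G(W_0\times\Gm)$. Hence $c$ is identified with the map \eqref{eq:toLambda} from $G(W_0\times\Gm)=G(W[1/t])$ to $\Lambda(W)$. This is an equivalence because $F(W)\to F(W_0)$ is one.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Both schemes are locally trivial, by the infinitesimal lifting property. The closure in $W\times_{k[[t]]}W'$ of the graph of the isomorphism is a modification of each. Proposition~\ref{prop:unstable} gives $G(W_0)\simeq G(W'_0)$, naturally in $G\in\cL$. Now use \eqref{eq:adj} and the Yoneda lemma.
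\end{proof}

For Theorem~\ref{thm:main}(2) we need the stable analogue, which consists of standard properties of unipotent nearby cycles \cite{Ayo07}. We include the proof for our possibly singular schemes. For $W\in\cN$, let $i\colon W_0\to W$ and $b_n\colon W\times_{\A^1}B^n\to W$ be the natural maps. As in \cite[Proposition~4.1]{Wu26}, put
\[
\Upsilon_W=\colim_{[n]\in\Delta^\op}i^*b_{n*}\one\in\CAlg(\SH(W_0)).
\]
This sifted colimit is computed on underlying objects. Exchange maps give algebra maps $\Upsilon_W\to g_{0*}\Upsilon_{W'}$, functorially in morphisms $g\colon W'\to W$.

\begin{prop}[Specialization over the special fiber]\label{prop:stable}
If $g$ is a modification, then $\Upsilon_W\to g_{0*}\Upsilon_{W'}$ is an equivalence. If $W$ is locally trivial, then the unit $\one\to\Upsilon_W$ is an equivalence.
\end{prop}

\begin{proof}
The first assertion follows from proper base change, since $g_{0*}$ preserves colimits. The second is local on $W_0$. Direct images commute with pullback along ind-smooth ring maps, by smooth base change and continuity \cite[Section~4.3]{CD19}. So \eqref{eq:regular} reduces us to $W=W_0\times\A^1$.

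Let $r\colon W\to W_0$ be the projection and $j\colon W[1/t]\to W$ the inclusion. The natural map $r_*M\to i^*M$ is an equivalence for $M=r^*E$ and for $M=i_*E$. By localization, it is also an equivalence for $M=j_*j^*r^*E$. By smooth base change, $b_{n*}\one$ has this last form. Hence
\[
\Upsilon_W\simeq\colim\,(W_0\times B^\bullet\to W_0)_*\one\simeq\one,
\]
where the last equivalence comes from Setup~\ref{setup:B}.
\end{proof}

\section{Twistor deformations}\label{sec:twistor}

Twistor deformations are due to Kaledin; see \cite[Section~2.1]{Kal08}. Namikawa proved their local triviality for terminal singularities \cite[Theorem~19]{Nam08}. We give a direct construction, with parameters, in which local triviality is part of the definition.

Let $Z$ be a symplectic variety and $L$ a line bundle on $Z$. The \emph{model} over an open subset $O\subset Z\times\Delta^n$ is the sheaf $\cO_O[[t]][z^{\pm1}]$, graded by powers of $z$, with the Poisson bracket
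\[
\{a,b\}=\{a,b\}_Z+(\partial_ta)(z\partial_zb)-(z\partial_za)(\partial_tb).
\]
Here $\{\ ,\ \}_Z$ is the bracket of $Z$, extended linearly over $k[\Delta^n][[t]][z^{\pm1}]$.

\begin{defn}
A \emph{twistor deformation} of $(Z,L)$ over $\Delta^n$ is a sheaf $\cA=\bigoplus_{m\in\mathbb Z}\cA_m$ of graded $k[\Delta^n][[t]]$-algebras on $Z\times\Delta^n$, with a Poisson bracket and a graded algebra isomorphism $\cA/t\cA\cong\bigoplus_mL^m$. We require it to be locally isomorphic to a model in which $z$ reduces to a generator of $L$. Isomorphisms must preserve all of these data.
\end{defn}

Twistor deformations restrict to open subsets of $Z$. They pull back along $\Delta^m\to\Delta^n$ by completed tensor product.

\begin{lem}\label{lem:twistor}
Fix $(Z,L)$ and $n$.
\begin{enumerate}
\item For a twistor deformation $\cA$, the map $h\mapsto\exp\{h,-\}$ is a bijection from $t^2\Gamma(\cA_0)$ to the set of automorphisms of $\cA$.
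\item If $H^2(Z,\cO)=0$, a twistor deformation exists.
\item If $H^1(Z,\cO)=0$, any two are isomorphic. Moreover, $\Gamma(\cA_0)$ is $t$-adically complete and $t$-torsion-free, with reduction $\cO(Z\times\Delta^n)$ modulo $t$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\phi$ be an automorphism of the model with $\phi\equiv\mathrm{id}+t^rD$ modulo $t^{r+1}$, where $r\ge1$. Then $D$ is a degree-preserving derivation of $\cO_O[z^{\pm1}]$. For $a\in\cO_O$ we have
\[
0=\{\phi z,\phi a\}\equiv-r\,t^{r-1}z\,Da\pmod{t^r},
\]
so $Da=0$. Thus $\phi$ acts on $\cA_m/t^{r+1}\cA_m$ as multiplication by $1+mt^ru$, for a unique $u\in\cO_O$. This description is invariant under all isomorphisms of twistor deformations. Conversely, adding $t^{r+1}v$ to $h\in t^2\cA_0$ changes $\exp\{h,-\}$, modulo $t^{r+1}$, by the automorphism with $u=(r+1)v\bmod t$. Successive approximation now proves (1) locally, hence globally. It also shows that the automorphism sheaf has a complete central filtration whose quotients are canonically $\cO$.

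Next, the models attached to two generators $z$ and $gz$ of $L$ are isomorphic. Indeed, $\xi=g^{-1}\{g,-\}_Z$ is a Poisson derivation of $\cO_O$. Put $\phi(z)=gz$ and $\phi(a)=e^{t\xi}a$ for $a\in\cO_O[[t]]$. For $a\in\cO_O$,
\[
\{gz,e^{t\xi}a\}=gz\,\xi(e^{t\xi}a)-gz\,\partial_t(e^{t\xi}a)=0.
\]
Also $\{t,gz\}=gz$, and $e^{t\xi}$ preserves $\{\ ,\ \}_Z$. So $\phi$ preserves the bracket.

For (2), choose models on a finite affine cover and isomorphisms on the overlaps. If the cocycle condition holds modulo $t^r$, its failure modulo $t^{r+1}$ is a \v Cech $2$-cocycle of $\cO$. This is a coboundary, so we can correct the isomorphisms without changing them modulo $t^r$. The corrections converge. For (3), correct local isomorphisms between two deformations in the same way, using $H^1(\cO)=0$. This vanishing also makes the maps $\Gamma(\cA_0/t^{r+1})\to\Gamma(\cA_0/t^r)$ surjective, which gives the last assertion.
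\end{proof}

\begin{setup}\label{setup:flop}
A \emph{symplectic flop} is a diagram $X\to Y\leftarrow X^+$ of projective birational morphisms of symplectic varieties, together with line bundles $L$ on $X$ and $L^+$ on $X^+$, with the following properties. Both morphisms preserve the symplectic forms and have exceptional loci of codimension at least two. The bundles are identified over the largest open subset $Y^\circ\subset Y$ over which both morphisms are isomorphisms. Finally, $L^{-1}$ and $L^+$ are ample over $Y$.

Let $\cU$ be the poset of affine open subsets of $Y$. For $V\in\cU$, put $V^\circ=V\cap Y^\circ$. Let $\cT_n(V)$ be the groupoid of triples $\tau=(\cA,\cA^+,\iota)$, where $\cA$ and $\cA^+$ are twistor deformations of $(X_V,L)$ and $(X^+_V,L^+)$ over $\Delta^n$, and $\iota$ is an isomorphism between their restrictions to $V^\circ$.
\end{setup}

\begin{lem}\label{lem:contractible}
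The groupoid $\cT_n(V)$ is nonempty and connected. For $\tau\in\cT_n(V)$, restriction identifies the global sections of $\cA_0$ over $X_V$, $V^\circ$ and $X^+_V$ with a single ring $R_\tau$. The space $|\cT_\bullet(V)|$ is contractible.
\end{lem}

\begin{proof}
Since the singularities are rational, $X_V$ and $X_V^+$ have no higher cohomology of $\cO$, and their ring of functions is $\cO(V)$. By Zariski's main theorem, $Y\setminus Y^\circ$ has codimension at least three. Since $Y$ is Cohen--Macaulay, it follows that $\cO(V^\circ)=\cO(V)$ and $H^1(V^\circ,\cO)=0$.

By Lemma~\ref{lem:twistor}(2) and (3), triples exist. The restriction maps on sections of $\cA_0$ are isomorphisms modulo $t$, hence isomorphisms. By Lemma~\ref{lem:twistor}(1), every automorphism over $V^\circ$ extends uniquely to $X_V$ and to $X_V^+$. So $\cT_n(V)$ is connected, and $\operatorname{Aut}(\tau)$ is naturally in bijection with $t^2R_\tau$.

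Choose $\tau\in\cT_0(V)$, and let $\tau_n$ be its pullback to $\Delta^n$. Then $\cT_\bullet(V)\simeq B\operatorname{Aut}(\tau_\bullet)$. The simplicial group $\operatorname{Aut}(\tau_\bullet)$ is contractible, because its underlying simplicial set is the $k[\Delta^\bullet]$-module $t^2R_{\tau_\bullet}$.
\end{proof}

The ring $R_\tau$ is a quotient of some $k[x_1,\dots,x_N][[t]]$, so it is finite-dimensional and excellent \cite{KS21}. The formal scheme $(X_V\times\Delta^n,\cA_0)$ is proper over $\operatorname{Spf}R_\tau$, and $\cA_{-1}$ is ample on its special fiber. By Grothendieck's existence theorem \cite[5.4.1 and 5.4.5]{EGA3}, it is the completion of a projective $R_\tau$-scheme $\cX_\tau$, functorially in $V$, $[n]$ and $\tau$. We define $\cX^+_\tau$ in the same way, using $\cA_1^+$. Both schemes are locally trivial.

The next statement extends \cite[Lemma~2.5]{Kal08}, and its proof follows the same idea.

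\begin{prop}[The generic fiber]\label{prop:generic}
The morphisms $\cX_\tau\to\Spec R_\tau\leftarrow\cX_\tau^+$ are modifications.
\end{prop}

\begin{proof}
We treat $\cX=\cX_\tau$; the other case is symmetric. Every $\tau$ is isomorphic to a pullback from $\Delta^0$, so by base change we may assume $n=0$. Put $R=R_\tau$. We have $\cO(\cX)=R$ by the theorem on formal functions. It therefore suffices to show that $\cX$ is quasi-finite over $R[1/t]$. Suppose that it is not. Then some fiber over a closed point of $\Spec R[1/t]$ contains a curve. The residue field of that point is finite over $k((t))$, because $R[1/t]$ is an affinoid algebra.

Let $\rho\colon\widetilde X\to X_V$ be the functorial resolution. Local vector fields on $X_V$ lift uniquely to vector fields on $\widetilde X$ tangent to the exceptional divisors \cite[Corollary~4.7]{GKK10}. (This is stated over $\C$, and it applies over $k$ because $\rho$ commutes with field extension.)

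Choose charts $\cA|_{O_i}\cong\cO_{O_i}[[t]][z_i^{\pm1}]$. In degree zero, the transition maps are the identity modulo $t$. So they have the form $\exp(\sum_{r\ge1}t^r\xi_r)$ with vector fields $\xi_r$. Their lifts glue the sheaves $\cO_{\rho^{-1}O_i}[[t]]$ to a smooth formal $k[[t]]$-scheme $\widetilde{\mathfrak X}$. They also preserve a $\rho$-ample exceptional divisor. Hence $\widetilde{\mathfrak X}$ algebraizes to a projective morphism $\widetilde\cX\to\cX$. This morphism is surjective, since the map on structure sheaves is injective after completion. We thus obtain a smooth projective curve $C$ over $k((t))$, mapping to a fiber of $\widetilde\cX\to\Spec R$, with
\begin{equation}\label{eq:deg}
\deg(\cA_1|_C)\ne0.
\end{equation}

We now use continuous differential forms over $k$, so that $dt\ne0$. On the $i$-th chart of $\widetilde{\mathfrak X}$, let $\sigma_i$ be the pullback of the regular extension of $\sigma$ to $\rho^{-1}O_i$. Over the smooth locus of $X_V$ the bracket of $\cA$ is nondegenerate, and the corresponding $2$-form is $\sigma_i+dt\wedge d\log z_i$. This form does not depend on $i$. Writing $z_j=g_{ij}z_i$ with $g_{ij}\in\cA_0^\times$, we get
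\begin{equation}\label{eq:forms}
\sigma_i-\sigma_j=dt\wedge d\log g_{ij}.
\end{equation}
The sheaf of $2$-forms on $\widetilde{\mathfrak X}$ is locally free, so \eqref{eq:forms} holds on the whole overlap.

By properness, the charts give a finite admissible cover of the rigid analytic curve $C^{\mathrm{an}}$. Its continuous $1$-forms over $k$ are an extension of $\Omega^1_{C^{\mathrm{an}}/k((t))}$ by $\cO\,dt$. So $\sigma_i$ pulls back to $dt\wedge\theta_i$ for a unique relative $1$-form $\theta_i$, and \eqref{eq:forms} gives $\theta_i-\theta_j=d\log g_{ij}$. Thus the Atiyah class of $\cA_1|_C$ vanishes in $H^1(C^{\mathrm{an}},\Omega^1)=H^1(C,\Omega^1)$. In characteristic zero this contradicts \eqref{eq:deg}.
\end{proof}

\section{Birational symplectic varieties}\label{sec:birational}

\begin{prop}[Invariance under a flop]\label{prop:flop}
Let $X\to Y\leftarrow X^+$ be a symplectic flop with structure maps $\pi$ and $\pi^+$. Then $G(X)\simeq G(X^+)$ naturally in $G\in\cL$, and $\pi_*\one\simeq\pi^+_*\one$ in $\CAlg(\SH(Y))$.
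\end{prop}

\begin{proof}
We treat both statements together. Let $T\to Y$ be of finite type, and let $W\in\cN$ be equipped with a map $e\colon W_0\to Y$ of finite type. For the first statement, put
\[
\cV=\Fun(\cL,\Spc),\qquad h(T)=(G\mapsto G(T)),\qquad\Psi(W)=(G\mapsto\Psi G(W)).
\]
For the second, put
\[
\cV=\CAlg(\SH(Y)),\qquad h(T)=(T\to Y)_*\one,\qquad\Psi(W)=e_*\Upsilon_W.
\]
In both cases $h$ is an $\A^1$-invariant Zariski sheaf with values in $\cV$. By Propositions~\ref{prop:unstable} and~\ref{prop:stable}, $\Psi$ inverts modifications, and the natural map $h(W_0)\to\Psi(W)$ is an equivalence for locally trivial $W$.

Let $\cT\to\cU\times\Delta$ be the category fibered in groupoids with fibers $\cT_n(V)$, and let $q\colon\cT\to\cU$ be the projection. For $(V,[n],\tau)\in\cT$, Proposition~\ref{prop:generic} gives equivalences
\begin{multline*}
h(X_V)\to h(X_V\times\Delta^n)\to\Psi(\cX_\tau)\leftarrow\Psi(\Spec R_\tau)\\
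\to\Psi(\cX^+_\tau)\leftarrow h(X^+_V\times\Delta^n)\leftarrow h(X^+_V).
\end{multline*}
These are natural transformations of functors $\cT^\op\to\cV$.

The functor $q$ is a cartesian fibration. Its fiber over $V$ has classifying space $|\cT_\bullet(V)|$, which is contractible by Lemma~\ref{lem:contractible}. Left Kan extension along $q^\op$ is computed by colimits over the fibers, so the counit $q_!q^*\to\mathrm{id}$ is an equivalence. Hence
\[
q^*\colon\Fun(\cU^\op,\cV)\longrightarrow\Fun(\cT^\op,\cV)
\]
is fully faithful. The zigzag therefore descends to equivalences $h(X_V)\simeq h(X^+_V)$ that are natural in $V\in\cU$. The poset $\cU$ covers $Y$ and is closed under intersections. Taking the limit over it gives $h(X)\simeq h(X^+)$.
\end{proof}

The following is a form of Kawamata's theorem that flops connect minimal models \cite{Kaw08}. We give the argument over $k$.

\begin{lem}\label{lem:flops}
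Let $X$ and $X'$ be $\Q$-factorial symplectic varieties, projective over $S$ and isomorphic in codimension one over $S$. Give $X'$ the symplectic form transported from $X$. Then $X$ and $X'$ are connected by finitely many symplectic flops over $S$.
\end{lem}

\begin{proof}
Let $U$ be a common open subset with complements of codimension at least two. Choose relatively ample divisors $A$ on $X$ and $A'$ on $X'$, and use the same letters for their strict transforms. The algebra
\[
\mathcal R=\bigoplus_{a,b\ge0}p_*\cO_X(aA+bA')
\]
is finitely generated over $\cO_S$. Indeed, we may check this over $\bar k$ and locally on the Stein factorization of $p$. There $K_X\sim0$, and $A$ and $A'$ are big and $\Q$-Cartier. So small multiples of them are $\Q$-linearly equivalent to $K_X+H+B$ and $K_X+H+B'$, for klt boundaries with $H$ ample and $B,B'\ge0$. Finite generation for such adjoint divisors is \cite[Corollary~1.1.9]{BCHM10}.

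For rational $s\in[0,1]$, put $D_s=(1-s)A+sA'$. Let $X_s$ be the relative Proj of the part of $\mathcal R$ on the ray through $(1-s,s)$. It is the ample model of the big divisor $D_s$. Thus $X_s$ is normal, $X\dashrightarrow X_s$ extracts no divisor, and $D_s$ is $\Q$-Cartier and relatively ample on $X_s$. Products of sections of multiples of $A$ and $A'$ embed $U$, so $U$ is open in $X_s$, with complement of codimension at least two. The form $\sigma$ extends to a nondegenerate form on $(X_s)_{\mathrm{reg}}$, and it is regular on a common resolution of $X$ and $X_s$. So $X_s$ is symplectic.

Apply variation of GIT \cite{Tha96} to the $\Gm^2$-action on $\Spec_S\mathcal R$. There are finitely many rational walls $s_i\in(0,1)$ such that $X_s$ is constant between consecutive walls, and there are projective morphisms
\[
X_{s_i-\epsilon}\longrightarrow X_{s_i}\longleftarrow X_{s_i+\epsilon}
\]
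that are the identity on $U$. On each outer variety $D_s$ is $\Q$-Cartier for two values of $s$, so $A$ and $A'$ are $\Q$-Cartier. On both, $D_{s_i}$ is pulled back from $X_{s_i}$. Hence $A'-A$ is anti-ample over $X_{s_i}$ on the left and ample on the right, and a multiple of it makes the diagram a symplectic flop. Finally, ampleness is open, so $X_s=X$ for $s$ near $0$ and $X_s=X'$ for $s$ near $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A birational map between terminal varieties with trivial canonical class, proper over $S$, is an isomorphism in codimension one \cite[Theorem~3.52]{KM98}. So Lemma~\ref{lem:flops} applies. Apply Proposition~\ref{prop:flop} to each flop. Pushing its second equivalence forward to $S$ proves (2). Its first equivalence gives
\[
\theta\colon G(X)\simeq G(X'),\qquad\text{naturally in }G\in\cL.
\]
By \eqref{eq:adj} and the Yoneda lemma, $\theta$ induces an equivalence $\Sigma X_+\simeq\Sigma X'_+$.

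It remains to treat the coalgebra structures. The two functors compared by $\theta$ preserve finite products. So $\theta$ is an equivalence of symmetric monoidal functors for the cartesian structures \cite[Section~2.4.1]{Lur17}. Let $\mathcal C$ be $\SH^{S^1}(k)$ or $\SH(k)$. The right adjoint $\Omega^\infty$ of $\Sigma^\infty_+\colon\cH(k)\to\mathcal C$ is lax symmetric monoidal and takes values in the full subcategory $\cL$. Composing it with $\theta$ gives an equivalence of lax symmetric monoidal functors
\[
\Map_{\mathcal C}(\Sigma^\infty_+X,-)\simeq\Map_{\mathcal C}(\Sigma^\infty_+X',-).
\]
Such functors are the commutative algebras for Day convolution, and the Yoneda embedding $\mathcal C^\op\to\Fun(\mathcal C,\Spc)$ is fully faithful and symmetric monoidal \cite{Gla16}. We therefore obtain an equivalence in $\CAlg(\mathcal C^\op)$, as required.
\end{proof}

\begin{cor}\label{cor:K}
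In the situation of Theorem~\ref{thm:main}, $\mathrm{KH}(X)$ and $\mathrm{KH}(X')$ are equivalent $E_\infty$-algebras over $\mathrm{KH}(S)$, and $X$ and $X'$ have isomorphic integral higher Chow groups. If both are smooth, then $\mathrm K(X)\simeq\mathrm K(X')$ as $E_\infty$-rings, and their integral Chow rings are isomorphic.
\end{cor}

\begin{proof}
Let $s\colon S\to\Spec k$ be the structure map and $E\in\CAlg(\SH(k))$. Since $p$ is proper, the $E$-cohomology of $X$ is $\operatorname{map}(\one,p_*\one\otimes s^*E)$ as an $E_\infty$-ring. Its Borel--Moore $E$-homology is $\operatorname{map}(p_*\one,s^!E)$. Apply Theorem~\ref{thm:main}(2) with $E=\mathrm{KGL}$ and $E=\mathrm H\mathbb Z$, which represent the stated theories.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $X$ be smooth, projective and non-uniruled. For a field extension $K/k$, the set $\pi_0^{\A^1}(X)(K)$ is $X(K)$ modulo chains of rational curves \cite[Theorem~2.4.3]{AM11}; the case of infinitely generated $K$ follows by continuity. A $K$-point lying over the generic point of $X$ is alone in its class. Otherwise, a nonconstant map $\PP^1_K\to X$ through it would spread out to a dominant family of rational curves. The same holds for the second variety $X'$.

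An equivalence in $\cH(k)$ gives an isomorphism of sheaves $\phi\colon\pi_0^{\A^1}(X)\to\pi_0^{\A^1}(X')$. Put $K=k(X)$ and let $\eta\in X(K)$ be the generic point. Represent $\phi[\eta]$ by a point $g\in X'(K)$, and let $K_0\subset K$ be the residue field of its image. Then $[\eta]=\phi^{-1}[g]$ is represented by a $K_0$-point, which must be $\eta$ itself. So $K_0=K$, and $g\colon X\dashrightarrow X'$ is birational onto its image. By symmetry the dimensions agree, so $g$ is birational.

Let $x\in X$ and $O=\cO^h_{X,x}$. The map $X'(O)\to\pi_0^{\A^1}(X')(O)$ is surjective \cite[Section~2, Corollary~3.22]{MV99}. So the image under $\phi$ of the tautological $O$-point of $X$ is represented by a morphism $\Spec O\to X'$. Over the fraction field of $O$, this morphism is in the class of $g$, hence equals $g$. By faithful flatness of $\cO_{X,x}\to O$, the map $g$ is regular at $x$. The same argument with $\phi^{-1}$ shows that $g^{-1}$ is regular, so $g$ is an isomorphism.

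For the last assertion, let $T$ be a complex K3 surface of degree two and Picard number one. The fibers of the double cover $T\to\PP^2$ form a plane in $T^{[2]}$. The Mukai flop along this plane is a compactified relative Jacobian, fibered over $\PP^2$ \cite{Muk84}. But $T^{[2]}$ has Picard number two, and both of its extremal contractions are birational: they are the Hilbert--Chow morphism and the contraction of the plane. So $T^{[2]}$ has no such fibration, and the two fourfolds are not isomorphic.
\end{proof}

\begin{rem*}
The same example shows that both conditions on the singularities in Theorem~\ref{thm:main} are needed. The symmetric square of $T$ is $\Q$-factorial but not terminal, and the contraction of the plane is terminal but not $\Q$-factorial. Each has smaller second Betti number than $T^{[2]}$.
\end{rem*}

\end{document}
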